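# Exact Scaling of Energy Relaxation in One-dimensional Lattices with Asymmetric Interactions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the scaling law $T\propto\lambda^{-2}\epsilon^{-(n-2)}$ for the lattice with interaction potential $x^2/2+\lambda x^n/n$, for every odd $n\ge5$, in the thermodynamic limit at low temperature $\epsilon$. Here $T$ is the time at which the equilibrium autocorrelation of the energy of a packet of modes has lost a small fixed fraction of its value. The upper and lower bounds match, with no logarithm and no correction to the exponent, and the prefactor is given by the golden rule. The lower bound also applies to the full equipartition time. The proof uses only the Hamiltonian dynamics. For a general odd polynomial nonlinearity, the rates add over Hermite components of the potential rather than over Taylor terms.

*Introduction.*—Statistical mechanics assumes that a weak nonlinearity redistributes energy among the normal modes of a large system. Since the experiment of Fermi, Pasta, Ulam and Tsingou (FPUT), a central question has been how long this takes. Consider the lattice
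$$H=\sum_j\frac{p_j^2}{2}+V(q_{j+1}-q_j),\qquad V(x)=\frac{x^2}{2}+\frac{\lambda x^n}{n}.\tag{1}$$
Using wave resonance theory [2], Fu, Zhang and Zhao [1] predicted the equipartition time $\lambda^{-2}\epsilon^{-(n-2)}$ for $n\ge4$. They also conjectured that the rates due to different powers in $V$ add. Their simulations gave the exponent $3.43$ instead of $3$ at $n=5$, and they proposed a correction for odd $n$ caused by the asymmetry of $V$. The prediction assumes the kinetic equation, whose validity is still treated as conditional [3].

In terms of $g=\lambda\epsilon^{(n-2)/2}$, the predicted time is the kinetic time $g^{-2}$. Rigorous results stop well short of it [4]. In thermal equilibrium, packet energies and Toda integrals are known to be conserved up to almost the inverse of the effective coupling [5]. For the quartic chain with random data, Vassilev and Wu [6] justified the first-order kinetic prediction up to almost $g^{-4/3}$. The kinetic time has been approached within logarithms for the integrable Benjamin–Ono equation, where no kinetic effect appears [7].

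In this Letter we reach a fixed multiple of $g^{-2}$ and show that a fixed amount of relaxation has occurred by then. As in Ref. [8], we exploit the invariance of the Gibbs measure. We avoid an expansion to all orders by adapting the a priori estimate for unbounded rough drivers [9]. A related dyadic treatment of the Dyson series was given for the Anderson model in Ref. [10]. The new input is a bound, free of logarithms, on the first two Dyson terms of the Liouville operator. Technical proofs are in the Supplemental Material (SM) below.

*Theoretical analysis.*—An odd potential is unbounded below and must be stabilized. We multiply its nonlinear term by $\chi(\lambda x^{n-2})$, where $\chi$ is a smooth cutoff, equal to one near zero and narrow enough that $\frac12\le V''\le2$. Measuring momenta and stretches $r_j=q_{j+1}-q_j$ in units of $\sqrt\epsilon$ gives a smooth potential
$$U(r)=\tfrac12r^2+gW(r)+g^2\widetilde W_g(r),\qquad\tfrac12\le U''\le2.\tag{2}$$
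Here $W=r^n/n$, and $\widetilde W_g,\widetilde W_g'$ are polynomially bounded uniformly in $g$. We treat every family (2) in which $W=\sum_kh_k\mathrm{He}_k$ is an odd polynomial, with $\mathrm{He}_k$ the monic Hermite polynomials. The infinite chain has a global flow preserving the product Gibbs measure with weights $e^{-p^2/2-U(r)}$ [11]. Brackets denote averages in this measure.

Set $w_{2j}=p_j$ and $w_{2j+1}=r_j-\langle r\rangle$. The harmonic equations become $\dot w_x=w_{x+1}-w_{x-1}$. The Fourier component of $w$ at $\theta\in(0,\pi)$ is the normal mode with wave number $2\theta$ and frequency
$$\omega(\theta)=2\sin\theta.$$
We keep this signed frequency on the whole circle. A packet is specified by a real even function $f$ with $\|f\|^2=\int f^2d\theta/2\pi=1$ and Fourier coefficients $\hat f$. Its energy fluctuation and autocorrelation are
$$Q_\ell=\frac1{2\sqrt\ell}\sum_{x,x'=1}^{2\ell}\hat f(x-x')\big(w_xw_{x'}-\langle w_xw_{x'}\rangle\big),\qquad C_f(t)=\lim_{\ell\to\infty}\langle Q_\ell(t)Q_\ell\rangle.$$
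Since $U''$ is bounded, the influence of a site on a distant site at fixed time decays faster than exponentially. The limit therefore exists for trigonometric polynomials $f$, and for all $f\in L^2$ by continuity. Equipartition requires $C_f$ to decay when $f$ has zero mean.

**Theorem.** *There is a constant $K$, independent of $f$, such that the following hold for small $g>0$.*

*(i) $C_f(0)=1+O(g)$, and $0\le C_f(0)-C_f(t)\le Kg^2(1+t)$ for all $t\ge0$.*

*(ii) Uniformly in $0\le\tau\le1$, as $g\to0$ at fixed $f$,*
$$\big|C_f(0)-C_f(\tau/g^2)-\Gamma(f)\tau\big|\le K\tau^{3/2}+o(1).\tag{3}$$

*(iii) The rate $\Gamma(f)$ is given by Eq. (9). It is strictly positive if $\deg W\ge5$ and $f$ is not constant.*

Let $T_\xi$ be the first time at which $C_f$ falls to $(1-\xi)C_f(0)$. By (i), $T_\xi\ge\xi/(2Kg^2)$ for every fixed $\xi\in(0,1)$ and small $g$. Now take odd $n\ge5$, nonconstant $f$ and small $\xi$. Applying (3) on either side of $\tau=\xi/\Gamma(f)$ gives, for all sufficiently small $g$,
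$$\boxed{\;T_\xi=\frac{\xi}{\Gamma(f)}\big[1+O(\xi^{1/2})\big]\,\lambda^{-2}\epsilon^{-(n-2)}.\;}\tag{4}$$
The constant in the error depends on $f$ but not on $\lambda$ or $\epsilon$.

To prove the theorem, we first make the invariant measure Gaussian. Below, $\lesssim$ allows constants that depend only on the data in (2). Let $\varphi$ be the increasing map that carries a standard Gaussian to the law of $r$, and put $a=1/\varphi'$. Define independent standard Gaussians $u_x$ by $p_j=u_{2j}$ and $r_j=\varphi(u_{2j+1})$. Section A of the SM shows that
$$ya-a'=U'(\varphi),\qquad a=1+gb+g^2\tilde a,\qquad b=\sum_k(k-1)h_k\mathrm{He}_{k-2}.\tag{5}$$
It also shows that $\tilde a$, $\tilde a'$ and $(\varphi(y)-y)/g$ are polynomially bounded uniformly in $g$.

Write $c_x=\partial/\partial u_x$, $c_x^*=u_x-c_x$ and $\dot c_x=c_{x+1}-c_{x-1}$. By (5), the Liouville operator is exactly
$$L=\sum_{x\ \rm odd}\big[\dot c_x^*\,a(u_x)\,c_x-c_x^*\,a(u_x)\,\dot c_x\big]=L_0+gA+g^2\tilde A.\tag{6}$$
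The three terms correspond to $1$, $b$ and $\tilde a$. Both $e^{tL}$ and the harmonic evolution $e^{tL_0}$ are unitary on the same Gaussian $L^2$ space. Moreover, $L_0$ commutes with the number operator $\mathcal N=\sum_xc_x^*c_x$.

For an operator $O$ write $O(s)=e^{sL_0}Oe^{-sL_0}$. The first two Dyson terms are
$$B_1(t)=g\int_0^tA(s)\,ds,\qquad B_2(t)=g^2\iint_{0<s<s'<t}A(s)A(s')\,ds\,ds'.$$
Put $\|\Psi\|_k=\|(\mathcal N+1)^{k\gamma}\Psi\|$, with $\gamma$ a large fixed number. The main estimate is proved in Secs. B and C of the SM.

**Proposition.** *There is a constant $K_0$ such that, with $\eta=K_0g\sqrt t$, for all $t\ge0$,*
$$\|B_j(t)\Psi\|_k\le\eta^j\|\Psi\|_{k+j}\qquad(j=1,2;\ \ k\ge0,\ k+j\le3).$$

Unitarity now controls all higher orders. Define
$$Y(t)=e^{tL}e^{-tL_0},\qquad D(t)=g^2\int_0^tY(s)\tilde A(s)\,ds,\qquad Z=Y-1-B_1-B_2-D.$$
Let $\rho(t)$ be the norm of $Z(t)$ from $\|\cdot\|_3$ to $\|\cdot\|_0$. By Sec. A we may enlarge $K_0$ so that $\|D\Psi\|_0\le\eta^2\|\Psi\|_1$. Duhamel's formula gives
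$$Z(t)=g\int_0^t[Y(s)-1-B_1(s)]A(s)\,ds,$$
so $\rho(t)=O(t^2)$ as $t\to0$.

Let a prime denote conjugation by $e^{tL_0}$, which preserves all the norms. From $Y(2t)=YY'$ we obtain
$$Z(2t)=Z+YZ'+(Y-1-B_1)B_1'+(Y-1)B_2'.$$
To bound the last two terms, split a vector at $(\mathcal N+1)^\gamma=1/(4\eta)$. On the upper part use $\|Y-1\|\le2$. On the lower part, which is absent if $\eta>1/4$, use $Y-1=B_1+B_2+D+Z$. With an absolute constant $K_1$, this gives
$$\|(Y-1)\Psi\|_0\le\Big(K_1\eta+\frac{\rho}{16\eta^2}\Big)\|\Psi\|_1,\qquad\|(Y-1-B_1)\Psi\|_0\le\Big(K_1\eta^2+\frac{\rho}{4\eta}\Big)\|\Psi\|_2.$$
Therefore $\rho(2t)\le\frac{37}{16}\rho(t)+2K_1\eta^3$. Since $\frac{37}{16}<2^{3/2}$ and $\rho/\eta^3\to0$ as $t\to0$, iteration yields $\rho\lesssim\eta^3$ for all $t$. Hence
$$\|(Y-1)\Psi\|_0\lesssim g\sqrt t\,\|\Psi\|_1,\qquad\|(Y-1-B_1)\Psi\|_0\lesssim g^2t\,\|\Psi\|_2.\tag{7}$$

Let $Q_\ell^0$ be $Q_\ell$ with $u$ in place of $w$. Independence of the sites and $\|w_x-u_x\|_{L^4}\lesssim g$ give $\|Q_\ell-Q^0_\ell\|\lesssim g$. The vector $Q^0_\ell$ has $\mathcal N=2$, and its norm tends to one. Also $\|L_0Q^0_\ell\|\to0$. For polynomial $f$ this holds because only boundary terms remain, and the general case follows by density.

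Since $2[C_f(0)-C_f(t)]=\lim_\ell\|e^{tL}Q_\ell-Q_\ell\|^2$, the first bound in (7) proves (i). The second gives
$$\limsup_{\ell\to\infty}\Big|\sqrt{2[C_f(0)-C_f(t)]}-\|B_1(t)Q^0_\ell\|\Big|\lesssim g^2t+g.\tag{8}$$
It remains to evaluate a harmonic quantity.

*General formula.*—Let $P_{k,\Theta}$ be the uniform probability measure on $\theta_1+\dots+\theta_k=\Theta$ (mod $2\pi$). Put $\Omega=\sum_i\omega(\theta_i)$ and $F=\omega f$. The rate in the theorem is
$$\Gamma(f)=\sum_{k\ge5}h_k^2\,\Gamma_k(f),\qquad\Gamma_k(f)=\frac{\pi k!}{2}\sum_{\sigma=0,\pi}\int\Big[\sum_{i=1}^kF(\theta_i)\Big]^2\delta(\Omega)\,dP_{k,\sigma}.\tag{9}$$
This formula defines $\Gamma_k$ for trigonometric polynomials, and it is extended to $L^2$ by continuity.

To derive it, take $f$ polynomial. Write $fu$ for the convolution of $u$ with $\hat f$, and $\dot u_x=u_{x+1}-u_{x-1}$. Let $\beta=\sum_kh_k\mathrm{He}_{k-1}$, so that $\beta'=b$ and $\beta+yb-b'=W'$. Up to boundary terms, (6) gives
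$$\sqrt\ell\,AQ^0_\ell=L_0\sum_{x\ \rm odd}\beta(u_x)(fu)_x-\sum_{k\ge3}kh_k\sum_{x\ \rm odd}\mathrm{He}_{k-1}(u_x)(f\dot u)_x.$$
The first term is a time derivative and contributes $O_f(g)$ to $B_1Q^0_\ell$. The remaining terms are already Wick ordered, because $\langle u_x(f\dot u)_x\rangle=0$. They are mutually orthogonal, and their harmonic time correlations per bond are $h_k^2\Lambda_k(s)$, where
$$\Lambda_k(s)=\frac{k!}{2}\sum_{\sigma=0,\pi}\int\Big[\sum_iF(\theta_i)\Big]^2\cos(s\Omega)\,dP_{k,\sigma}.$$

For $k\ge5$, write $\Lambda_k$ in real space with the propagator $G$ of Sec. B. Hölder's inequality and (B1) give
$$|\Lambda_k(s)|\lesssim_f\sum_x|G(x,s)|^5\lesssim(1+|s|)^{-4/3}\log(2+|s|).$$
Thus $\Gamma_k=\int_0^\infty\Lambda_k\,ds$ converges absolutely.

For $k=3$ and $\sigma=0$ we have $|\sum_i\sin m\theta_i|=4\prod_i|\sin(m\theta_i/2)|$. Since $F$ is a sine polynomial, $|\sum_iF(\theta_i)|\lesssim_f|\Omega|$. The case $\sigma=\pi$ follows by shifting every angle by $\pi$. The cubic contribution to $\|B_1Q^0_\ell\|$ is therefore $O_f(g)$.

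It follows that $\|B_1(\tau/g^2)Q^0_\ell\|^2\to2\Gamma(f)\tau$ as $\ell\to\infty$ and then $g\to0$, uniformly for $\tau\le1$. The Proposition bounds this quadratic form by a constant times $\tau\|f\|^2$. Taking $W=\mathrm{He}_k$ shows that each $\Gamma_k$ is bounded, and the convergence extends to all $f\in L^2$. Together with (8), this proves (ii).

For (iii), suppose $\Gamma_k(f)=0$ for some $k\ge5$. Let $\Theta'$ and $\Omega'$ be the sums of the first $k-2$ angles and frequencies, and let $\mathcal O$ be the open set $|\Omega'|<4|\sin(\Theta'/2)|$. On $\mathcal O$ the resonance conditions with $\sigma=0$ determine the last pair, up to exchange, from $(\Theta',\Omega')$. The resonant measure has density bounded below there.

Approximating $f$ by polynomials, we see that $\sum_{i\le k-2}F(\theta_i)$ is an $L^2(\mathcal O)$ limit of smooth functions of $(\Theta',\Omega')$. The field $(\cos\theta_2-\cos\theta_3)\partial_1+\text{cyclic}$ annihilates $\Theta'$ and $\Omega'$. Hence, as distributions on $\mathcal O$,
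$$(\cos\theta_2-\cos\theta_3)F'(\theta_1)+\text{cyclic}=0.$$
Every value of $\theta_1$ occurs in $\mathcal O$ with $\cos\theta_2\ne\cos\theta_3$. Indeed, take $\theta_2=\theta_1+\pi$, take $\theta_3$ near $0$ or $\pi$, and set the other angles to zero. Testing in all variables but $\theta_1$ shows that $F'$ is affine in $\cos\theta$ locally, and hence globally. Since $F$ is odd and periodic, $F\propto\sin\theta$, so $f$ is constant. This completes the proof of the theorem.

Equation (9) replaces the addition rule conjectured in Ref. [1]. For $W=r^7/7$ the rate is $9\Gamma_5+\Gamma_7/49$, so five-wave processes contribute at the same order as seven-wave ones. Adding the term $-3r^5$ *lowers* the rate to $\Gamma_7/49$. This would be impossible if the rates of Taylor terms were additive.

*Conclusion.*—For every odd $n\ge5$, equilibrium energy exchange between modes sets in at a time of exact order $\lambda^{-2}\epsilon^{-(n-2)}$. The asymmetry of the potential does not change the exponent, and the prefactor does not depend on the cutoff $\chi$.

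The result has limits. It concerns equilibrium correlations, whereas the simulations of Ref. [1] start far from equilibrium. The upper bound holds for a small fixed $\xi$, and we do not prove that $C_f$ decays completely. For $n=3$ the rate (9) vanishes, and we obtain only a lower bound on the time. Even $n$ is not covered.

## Supplemental Material

### A. Gaussian coordinates

Here $O(g^j)$ denotes a function bounded by $g^j$ times a fixed polynomial. Put $U_*=U-r^2/2$ and $U_\alpha=r^2/2+\alpha U_*$ for $0\le\alpha\le1$. Let $\varphi_\alpha$ be the increasing map from the standard Gaussian to the density $\varrho_\alpha\propto e^{-U_\alpha}$. Since $\frac12\le U_\alpha''\le2$, Caffarelli's contraction theorem [12] gives $2^{-1/2}\le\varphi_\alpha'\le2^{1/2}$.

Differentiating the distribution functions gives $\partial_\alpha\varphi_\alpha=v_\alpha(\varphi_\alpha)$, where
$$v_\alpha(r)=\frac1{\varrho_\alpha(r)}\int_{-\infty}^r\big(U_*-\langle U_*\rangle_\alpha\big)\varrho_\alpha.$$
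The integral also equals minus the integral over $(r,\infty)$. Using the appropriate tail and uniform convexity, we get $v_\alpha=O(g)$ and $\partial_\alpha v_\alpha=O(g^2)$. The identity $v_\alpha'=U_\alpha'v_\alpha+U_*-\langle U_*\rangle_\alpha$ then gives $v_\alpha',v_\alpha''=O(g)$ and $\partial_\alpha v_\alpha'=O(g^2)$.

Integration in $\alpha$ yields
$$\varphi=y+v_0+O(g^2),\qquad\log\varphi'=v_0'+O(g^2).$$
Here $v_0=-g\beta+O(g^2)$ and $v_0'=-gb+O(g^2)$. Thus $a=1+gb+O(g^2)$. Differentiating $\varrho_1(\varphi)\varphi'=\varrho_0$ gives $ya-a'=U'(\varphi)$, and so $a'=gb'+O(g^2)$. This proves (5).

Multiplication by a polynomially bounded function of $u_x$ is bounded relative to a power of $\mathcal N+1$. Also
$$\Big\|\sum_xc_x^*\Phi_x\Big\|^2\le\sum_x\|\Phi_x\|^2+\sum_{x,x'}\|c_{x'}\Phi_x\|^2.$$
Hence $\|\tilde A\Psi\|_0\lesssim\|\Psi\|_1$ for large $\gamma$, and the same holds for $A$ and $L_0$. Since the generator is closed, (6) extends from local polynomials to all vectors with $\|\Psi\|_1<\infty$.

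### B. Phase-space estimates

The harmonic propagator is $G(x,s)=\int e^{ix\theta+is\omega}d\theta/2\pi$. Define
$$\kappa_m(\Theta,s)=\sum_xG(x,s)^me^{-ix\Theta}=\int e^{is\Omega}dP_{m,\Theta},\qquad d=d(\Theta)=|\sin(\Theta/2)|.$$
Under $P_{2,\Theta}$, the variable $\Omega$ is $4d$ times the cosine of a uniform angle. Thus $\kappa_2=J_0(4sd)$. We have $\sum_xG^2=1$ and, for $|s|\ge1$,
$$\sup_x|G|\lesssim|s|^{-1/3},\qquad\sup_x|\partial_s^2G|\lesssim|s|^{-1/2},\qquad\sum_xG^4\lesssim\frac{\log(2+|s|)}{|s|}.\tag{B1}$$
The first two bounds follow from van der Corput's lemma [13], applied for the second on dyadic ranges of $|\sin\theta|$. The third is Parseval's identity for $\kappa_2$.

**Lemma.** *Let $0<\mu\le\zeta$. The following hold uniformly in $y$, $\Theta$ and $T$.*

*(a) Under $P_{2,\Theta}$,*
$$P\{|\Omega-y|\le\zeta\}\lesssim\zeta(\zeta+d)^{-1/2}\big(\zeta+\big||y|-4d\big|\big)^{-1/2}\le(\zeta/d)^{1/2}.$$
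*If $\zeta\le d$, then also $P\{|\Omega-y|\le\mu\}\lesssim(\mu/\zeta)^{1/2}P\{|\Omega-y|\le2\zeta\}$.*

*(b) For $m\ge3$, $P_{m,\Theta}\{|\Omega-y|\le\zeta\}\lesssim\zeta^{3/5}$.*

*In (c) and (d), let $m$ be even, $\Theta\in\{\theta,\theta+\pi\}$, $\omega=\omega(\theta)$ and $\Delta=\Omega-\omega$.*

*(c) $\omega^2\big|\int_0^T\kappa_m(\Theta,s)e^{-is\omega}ds\big|\lesssim1$ and $\omega^2P_{m,\Theta}\{|\Delta|\le\zeta\}\lesssim\zeta$.*

*(d) If $y$ is any function of $\theta_3,\dots,\theta_m$, then*
$$\omega^2P_{m,\Theta}\{|\Delta|\le\zeta,\ |\Delta-y|\le\mu\}\lesssim\zeta\big[(\mu/\zeta)^{1/2}+\zeta^{1/2}\big].$$

*Proof.* (a) Integrate the density $\pi^{-1}(16d^2-\Omega^2)^{-1/2}$. For the second claim we may assume that the smaller window meets the support. The first bound is then also a lower bound, up to a constant, for the window of radius $2\zeta$. Taking the ratio proves the claim.

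(b) By conditioning, it suffices to take $m=3$ and $\zeta<1/2$. Apply (a) at fixed $\theta_1$, and then Cauchy–Schwarz in $\theta_1$. The factor $(\zeta+d)^{-1}$ integrates to $O(\log\zeta^{-1})$. The other factor involves
$$y-2\sin\theta_1\pm4\sin\frac{\Theta-\theta_1}{2}.$$
Its modulus is that of a monic quartic polynomial in $e^{i\theta_1/2}$. It is therefore below $\delta$ on a set of measure $O(\delta^{1/4})$, and the second integral is $O(\zeta^{-3/4})$. The probability is $\lesssim\zeta^{5/8}(\log\zeta^{-1})^{1/2}\lesssim\zeta^{3/5}$.

(c) For $m=2$ we have $|\omega|=4d\sqrt{1-d^2}$, so $4d-|\omega|\ge2d^3$. The probability bound follows from (a). The asymptotics of $J_0$ give
$$\Big|\int_0^TJ_0(x)e^{i\alpha x}dx\Big|\lesssim(1-|\alpha|)^{-1/2}\qquad(|\alpha|<1).$$
With $|\alpha|=\sqrt{1-d^2}$, this proves the integral bound.

For $m\ge4$, both claims follow from
$$\omega^2|\kappa_m(\Theta,s)|\lesssim(1+|s|)^{-7/6},\tag{B2}$$
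the second by Fourier inversion. For $m\ge6$, (B2) follows from (B1). For $m=4$ and $s\ge1$, write
$$\kappa_4=\int J_0\Big(4s\sin\frac\vartheta2\Big)J_0\Big(4s\sin\frac{\Theta-\vartheta}2\Big)\frac{d\vartheta}{2\pi},\qquad\delta=s^{-1/3}.$$
If $|\omega|\le8\delta$, use (B1). Otherwise, the $\delta$-neighborhoods of $\vartheta=0$ and $\vartheta=\Theta$ contribute $\lesssim s^{-1}(\delta/|\omega|)^{1/2}$.

Outside these neighborhoods, insert the leading asymptotics of $J_0$, with total error $O(s^{-2}\delta^{-2})$. The resulting phases are sinusoids in $\vartheta/2$, with amplitude $8s|\sin(\Theta/4)|$ or $8s|\cos(\Theta/4)|$. Both are $\gtrsim s|\omega|$. The prefactors have supremum and variation $O(1/(s\delta))$. Van der Corput's lemma bounds this part by $(s|\omega|)^{-1/2}(s\delta)^{-1}$, which proves (B2).

(d) If $|\omega|\le8\zeta$, the bound is immediate. Otherwise condition on $\theta_3,\dots,\theta_m$ and put $d_{12}=d(\theta_1+\theta_2)$. Where $d_{12}\ge\zeta$, part (a) bounds the conditional probability by a constant times $(\mu/\zeta)^{1/2}P\{|\Delta|\le4\zeta\}$. Now average and use (c).

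The case $d_{12}<\zeta$ cannot occur for $m=2$, since then $|\omega|\le4d_{12}$. For $m\ge4$ it has probability $O(\zeta)$, and the other $m-2$ frequencies must sum to within $5\zeta$ of $\omega$. Given $\theta_1,\theta_2$, this has probability $\lesssim(\zeta/|\omega|)^{1/2}$ for $m=4$ by (a), and $\lesssim\zeta^{3/5}$ for $m\ge6$ by (b). ∎

### C. Proof of the Proposition

The case $t\le1$ is immediate, so let $t\ge1$. We omit the factors of $g$ and write $[\Delta]=1/t+|\Delta|$.

A normal-ordered operator with a fixed number of legs has norm at most that of its kernel times a power of $\mathcal N+1$, and it changes $\mathcal N$ by a bounded amount. It therefore suffices to prove the kernel bounds $t^{1/2}$ for $B_1$ and $t$ for $B_2$.

**1. Vertices.** Expand $b(u_x)$ in normal order. Use $[L_0,c_x]=\dot c_x$ and $[L_0,c_x^*]=\dot c_x^*$. Then $A$ is a finite linear combination of
$$M_{ij}=\sum_{x\ \rm odd}c_x^{*i}c_x^{j-1}\dot c_x,\qquad\Big[L_0,\sum_{x\ \rm odd}c_x^{*i}c_x^j\Big]\qquad(i>j\ge1,\ \ i+j\text{ odd})$$
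and their adjoints. Because $x$ is odd, momentum is conserved up to a shift $\sigma\in\{0,\pi\}$. We treat the two shifts separately.

The kernel of $M_{ij}(s)$ is a constant times $\Omega_{\rm in}e^{is\Delta}$, where $\Delta=\Omega_{\rm out}-\Omega_{\rm in}$. Its time integral is $\lesssim|\Omega_{\rm in}|/[\Delta]$. We call $M_{m1}$ a *splitting* and its adjoint a *merger*. Here $m$ is even.

The commutators have bounded time integrals. For $j\ge2$ we have $i\ge3$. Schur's test with Lemma (a) and (b) then bounds the squared norm of $\int_0^tM_{ij}(s)ds$ by
$$\sup\int\frac{dP_{i,\Theta}}{[\Delta]}\cdot\sup\int\frac{\Omega_{\rm in}^2\,dP_{j,\Theta}}{[\Delta]}\lesssim t^{2/5}t^{1/2}.$$
For a splitting or merger, Lemma (c) gives the squared norm bound
$$\sup\ \omega^2\int[\Delta]^{-2}dP_{m,\Theta}\lesssim t.\tag{C1}$$
This proves the estimate for $B_1$.

For $B_2$, tile the triangle $s<s'$ by products of the left and right halves of dyadic subintervals of $[0,t]$. If at least one vertex is neither a splitting nor a merger, the total is
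$$\lesssim\sum_h\frac th\,h^{1/2}\min(h,h^{9/20})\lesssim t,$$
where $h$ runs over the dyadic lengths. Only pairs of splittings and mergers remain.

**2. Two vertices.** Normal ordering gives finitely many diagrams, according to the number $p$ of lines joining the vertices. Let $\Delta_L,\Delta_R$ be the frequency mismatches of the left and right vertices, and let $\Delta=\Delta_L+\Delta_R$. The time integral is
$$I(\Delta_L,\Delta_R)=\iint_{0<s<s'<t}e^{is\Delta_L+is'\Delta_R}\,ds\,ds'.$$
Integrating first in the variable with the larger mismatch gives
$$|I|\lesssim\frac1{[\Delta_L][\Delta_R]}+\mathcal R,\qquad\mathcal R=\frac{\mathbf 1\{4[\Delta]\le\min([\Delta_L],[\Delta_R])\}}{[\Delta][\Delta_R]}.\tag{C2}$$
On the support of $\mathcal R$, the quantities $[\Delta_L]$, $[\Delta_R]$, $|\Delta_L|$ and $|\Delta_R|$ are comparable.

The momenta of a diagram can be parametrized by the incoming ones together with a measure $P_{m,\Theta}$ at each splitting. They can also be parametrized by the outgoing ones together with such a measure at each merger. Let $\omega_L,\omega_R$ be the frequencies of the two single legs. Cauchy–Schwarz bounds the squared norm of a kernel $|\omega_L\omega_R|\psi_L\psi_R$ by the product of $\sup\omega^2\int\psi^2dP$ over the two vertices. An indicator of the domain may be kept in either factor. By (C1), the first term of (C2) always contributes $O(t)$.

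**3. Diagrams with a free pair.** Suppose a splitting has two external outgoing legs. If both vertices are splittings, choose the left one. The mismatch of the other vertex does not depend on the relative momentum of this pair.

Restrict $\mathcal R$ to $[\Delta_R]\sim\zeta$ and $[\Delta]\sim\mu$. Apply Lemma (d) at the chosen vertex and Lemma (c) at the other. The norm of this piece is
$$\lesssim\frac1\mu\big[(\mu/\zeta)^{1/4}+\zeta^{1/4}\big].$$
The sum over dyadic $1/t\le\mu\le\zeta\lesssim1$ is $O(t)$. A merger with two external incoming legs is treated by exchanging in and out.

The remaining diagrams have a merger of $m$ legs on the left, a splitting into $m'$ legs on the right, and $p\ge\max(m,m')-1$. Since $m$ and $m'$ are even, $m=m'$ and $p\in\{m,m-1\}$.

**4. The case $p=m$.** This is a one-particle operator taking $\theta$ to $\theta'\in\{\theta,\theta+\pi\}$. Its kernel is a constant times
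$$\omega(\theta)^2\iint_{0<s<s'<t}\kappa_m(\theta+\sigma,s'-s)\,e^{is\omega(\theta')-is'\omega(\theta)}\,ds\,ds'.$$
Integrate in $s'$ first. Lemma (c) gives $O(t)$.

**5. The case $p=m-1$ with $m\ge4$.** Put $e_{x,s}(\theta)=e^{ix\theta+is\omega}$ and $\dot e=\partial_se$. For two-particle vectors $\Psi,\Phi$, the matrix element is bounded by
$$\iint ds\,ds'\sum_{x,x'}|G(x'-x,s'-s)|^3\,|\Psi(\dot e_{x,s},e_{x',s'})|\,|\Phi(e_{x,s},\dot e_{x',s'})|.$$
At fixed $s$, the $e_{x,s}$ form an orthonormal basis. By Cauchy–Schwarz, the norm is at most $t\mathcal K$, where
$$\mathcal K=\sup_{\|\phi\|=1}\int_{\mathbb R}ds\sum_x|G(x,s)|^3|\psi_s(x)|^2,\qquad\psi_s(x)=(\dot e_{x,s},\phi).$$
Interpolating (B1) with the $\ell^2$ bound, convolution by $\partial_s^2G$ maps $\ell^{8/7}$ to $\ell^8$ with norm $\lesssim|s|^{-3/8}$. The $TT^*$ argument gives $\int_{|s|\le h}\|\psi_s\|_{\ell^8}^2ds\lesssim h^{5/8}$.

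The sum over $x$ is at most $\|G\|_{\ell^4}^3\|\psi_s\|_{\ell^8}^2$. The range $|s|\sim h\ge1$ therefore contributes $\lesssim h^{-1/8}\log(2+h)$. Summing over dyadic $h$ shows that $\mathcal K$ is finite.

**6. The case $m=2$, $p=1$.** Here a cancellation is needed. The splitting is $\theta_1\to(\theta_3,q)$ and the merger is $(\theta_2,q)\to\theta_4$. Thus
$$\Delta_R=\omega_3+\omega_q-\omega_1,\qquad\Delta_L=\omega_4-\omega_2-\omega_q,$$
and the kernel is $\omega_1\omega_4I(\Delta_L,\Delta_R)$ up to a constant.

Since the vectors are symmetric, we may average over the relabeling $1\leftrightarrow2$, $3\leftrightarrow4$, $q\to-q$. This exchanges the two mismatches and the two shifts. Now $I(\Delta_L,\Delta_R)+I(\Delta_R,\Delta_L)$ is the integral over the full square, which is $\lesssim1/([\Delta_L][\Delta_R])$. By step 2, it remains to bound the kernel $|\omega_1\omega_4-\omega_2\omega_3|\mathcal R$. With $\nu=\omega_1+\omega_2$,
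$$\omega_1\omega_4-\omega_2\omega_3=\omega_q\nu+\omega_1\Delta_L-\omega_2\Delta_R.$$
The last two terms give a kernel $\lesssim1/[\Delta]\le t$, and hence a norm $O(t)$. The same holds for the first term where $|\nu|\le K_2[\Delta]$, with $K_2$ a large constant.

On the rest, $|\nu|$ is comparable to $|\omega_3+\omega_4|$, so the situation is symmetric between in and out. By Schur's test and summation over dyadic $\mu\ge1/t$, it suffices to prove, for fixed $\theta_1,\theta_2$,
$$\int_E\frac{|\omega_q\nu|}{|\Delta_R|}\,dq\lesssim1.\tag{C3}$$
Here $E$ is the part of the support of $\mathcal R$ where $\mu/2<[\Delta]\le\mu$, and we may assume $|\nu|\ge8\mu$. On $E$ we have $|\Delta_R|\gtrsim\mu$. By relabeling, assume $|\omega_1|\ge|\omega_2|$.

For the three legs of the splitting, put $d_i=|\sin(\theta_i/2)|$ if its shift is $0$, and $d_i=|\cos(\theta_i/2)|$ if its shift is $\pi$. Then
$$|\Delta_R|=8d_1d_3d_q,\qquad|\omega_i|\le4d_i,\qquad d_q\le d_1+d_3,\qquad|\nu|\le8d_1.$$
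For dyadic $\delta$, let $E_\delta=E\cap\{\delta/2<d_3\le\delta\}$, so that $|E_\delta|\lesssim\delta$. Its contribution to (C3) is $\lesssim|\nu||E_\delta|/(d_1\delta)$. There are three cases.

- **$\delta\ge d_1$.** If $E_\delta$ is nonempty, then $\mu\lesssim d_1\delta^2$. As a function of $q$, $\omega_3+\omega_4$ is a sinusoid of amplitude at least $|\nu|/2$. Lemma (a) gives $|E_\delta|\lesssim(\mu/|\nu|)^{1/2}$. The contribution is $\lesssim(\mu/(d_1\delta^2))^{1/2}$.

- **$\delta<d_1$ and $|\nu|\le16\delta$.** The contribution is $\lesssim\delta/d_1$.

- **$\delta<d_1$ and $|\nu|>16\delta$.** If $E_\delta$ is nonempty, then $\mu\lesssim d_1^2\delta$. The set $\{|\Delta|\le\mu,\ d_3\le\delta\}$ consists of boundedly many intervals. On them $|\omega_3|\le|\nu|/4$ and $|\omega_4|\ge5|\nu|/8$, so
$$|\partial_q\Delta|=2|\cos\theta_3-\cos\theta_4|\ge\tfrac14|\omega_4^2-\omega_3^2|\gtrsim\nu^2.$$
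Hence $|E_\delta|\lesssim\min(\delta,\mu/\nu^2)\le(\delta\mu)^{1/2}/|\nu|$. The contribution is $\lesssim(\mu/(d_1^2\delta))^{1/2}$.

In each case the sum over the allowed dyadic $\delta$ is a bounded geometric series. This proves (C3) and the Proposition. ∎
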